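\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{defini}[theo]{Definition}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\pp}{{\bf p}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Ran}{{\rm Ran}\,}

\title{Poisson statistics for random lattice operators\\ with singular disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Localized eigenvalues are expected to behave like independent random points, whatever the law of the disorder. This paper proves this for the Anderson model on $\ZM^d$ with an arbitrary bounded i.i.d.\ potential. The usual output of a multiscale analysis is shown to imply that the eigenvalues are simple, that the integrated density of states satisfies a weak H\"older bound at almost every energy, and that the unfolded eigenvalues have Poisson statistics with exponentially distributed spacings. This applies to Bernoulli potentials in dimensions one, two and three. Minami's estimate is replaced by a second moment bound for changes of the potential at a single site. In one dimension, a renewal argument gives Poisson statistics at individual energies and also covers random hopping models.
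\end{abstract}

\section{Intuition and main result}
\label{sec-intro}

The question treated here is already visible in the random hopping model
\begin{equation}
\label{eq-hop}
(H\psi)(n)\;=\;-\,t(n+1)\psi(n+1)\,-\,t(n)\psi(n-1)\;,\qquad\psi\in\ell^2(\ZM)\;.
\end{equation}
Dorsch and Schulz-Baldes \cite{DS} bounded its integrated density of states (IDS) $\Nn$ near the band center by comparing the turns of the Pr\"ufer phase with a renewal process. For Bernoulli distributed hopping terms, their plots show an irregular and apparently self-similar IDS, with eigenvalues piling up in clusters. Such clusters could have two origins: the eigenvalues may be correlated, or they may be independent points drawn from a singular measure. To tell these apart, one replaces each eigenvalue $E$ by its {\it unfolded} value $\Nn(E)$, which makes the mean density constant. Localization is expected to force the unfolded eigenvalues to form a Poisson process. The aim of this paper is to prove this without any regularity of the disorder, and not only in one dimension.

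\vspace{.2cm}

The main object is the Anderson model on $\ell^2(\ZM^d)$,
\begin{equation}
\label{eq-And}
(H\psi)(x)\;=\;-\sum_{y\sim x}\psi(y)\,+\,V(x)\psi(x)\;.
\end{equation}
The $V(x)$ are independent with a common law $\pp$, whose support $\Sigma$ is compact and contains at least two points. Nothing else is assumed about $\pp$. The IDS $\Nn(E)=\EE\,\langle\delta_0,\chi_{(-\infty,E]}(H)\delta_0\rangle$ is continuous \cite{DeS}, and the associated measure is also denoted by $\Nn$. Set $|x|=\max_i|x_i|$ and $\Lambda_n=\{x\in\ZM^d:|x|\leq n\}$, and write $H_Q$ for the restriction of $H$ to a cube $Q$. If $E_1\leq E_2\leq\ldots$ are the eigenvalues of $H_{\Lambda_L}$, then the unfolded process seen from $u\in[0,1]$ is
$$
\xi_{L,u}\;=\;\sum_j\delta_{|\Lambda_L|(\Nn(E_j)-u)}\;.
$$

Let us describe the mechanism. Consider an eigenfunction $\psi$ localized near the origin, and let $\varrho$ be its size outside $\Lambda_n$. The potential in $\Lambda_n$ determines the eigenvalue up to about $\varrho^2$. In the next shell there is a site $x$ with $|\psi(x)|\approx\varrho$, and changing $V(x)$ moves the eigenvalue by about $\varrho^2$. Every shell therefore gives the eigenvalue an opportunity to miss a prescribed tiny interval. If these opportunities have a reasonable probability, the law of the eigenvalue is spread out. Two eigenvalues with distant centers are almost independent, so that they then rarely come close to each other.

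\vspace{.2cm}

The difficulty is that the sites carrying $\psi$ may be few, and that their position depends on the potential in the shell itself. The modified potentials could thus all fall into a set of very small probability, each of them being reached in many ways. The main step of the proof excludes this. Suppose that two potentials lead to the same one by changes at $x$ and $y$ respectively, and that each of the two eigenfunctions is negligible at the other site. The three potentials are corners of a square, and both eigenfunctions are approximate eigenfunctions at the fourth corner. A perturbation of rank one adds at most one dimension to an eigenspace. Hence the fourth corner leaves few possibilities for $x$ and $y$. Counting squares from that corner yields the required second moment bound.

\vspace{.2cm}

\noindent{\bf Hypothesis:} {\it $I$ is a compact interval with the following two properties.}

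\vspace{.1cm}

\noindent{\rm (L1)} {\it Almost surely, the range of $\chi_I(H)$ has an orthonormal basis of exponentially decaying eigenfunctions.}

\vspace{.1cm}

\noindent{\rm (L2)} {\it There are $m,p>0$ and $\beta\in(0,1)$, and for each large integer $\ell$ a cube $Q$ with $\Lambda_{\ell/8}\subset Q\subset\Lambda_\ell$, such that for each $E\in I$ one has, with probability at least $1-\ell^{-p}$,}
\begin{equation}
\label{eq-L2}
\|(H_Q-E)^{-1}\|\leq e^{\ell^\beta}\;,\qquad
|(H_Q-E)^{-1}(x,y)|\leq e^{-m\ell}\quad\mbox{\it for }x\in\Lambda_{\ell/16}\,,\;y\in\partial Q\;.
\end{equation}

\noindent Here $\partial Q$ is the inner boundary of $Q$. These are the conclusions of a multiscale analysis. It is important that $p$ may be arbitrarily small, because the estimates available for Bernoulli potentials have a small $p$. Let $U=\{\Nn(E):E\in I\}$, and let $\Phi(f)=\exp(-\int(1-e^{-f(s)})\,ds)$ be the Laplace functional of the Poisson process of intensity one.

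\begin{theo}
\label{theo-main}
Suppose that {\rm (L1)} and {\rm (L2)} hold and that $U$ has positive length $|U|$.

\vspace{.1cm}

\noindent{\rm (i)} Almost surely, all eigenvalues of $H$ in $I$ are simple.

\vspace{.1cm}

\noindent{\rm (ii)} There is $\kappa>0$ such that, for $\Nn$-almost every $E\in I$ and all $\delta\in(0,\delta_0(E))$,
$$
\Nn(E+\delta)-\Nn(E-\delta)\;\leq\;\exp\big(-|\log\delta|^\kappa\big)\;.
$$

\noindent{\rm (iii)} For every bounded measurable $f\geq0$ of compact support, as $L\to\infty$,
$$
\int_U\big|\EE\,e^{-\xi_{L,u}(f)}-\Phi(f)\big|\,du\;\to\;0\;,
\qquad
\frac{1}{|U|}\int_Ue^{-\xi_{L,u}(f)}\,du\;\to\;\Phi(f)\quad\mbox{in probability}\;.
$$

\noindent{\rm (iv)} For every $s>0$, as $L\to\infty$,
$$
\frac{\#\{j\,:\,E_j\in I\,,\;|\Lambda_L|(\Nn(E_{j+1})-\Nn(E_j))>s\}}{\#\{j\,:\,E_j\in I\}}\;\to\;e^{-s}\qquad\mbox{in probability}\;.
$$
\end{theo}

The first limit in (iii) says that $\xi_{L,u}$ is close to a Poisson process for all $u$ outside a set of vanishing measure. The second says that a single large sample, seen from a random reference point, looks like a Poisson process.

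\vspace{.2cm}

In one dimension no average over $u$ is needed, and the hopping terms may be random. Add a potential $V(n)\psi(n)$ to \eqref{eq-hop}. Suppose that the vectors $(t(2n),t(2n+1),V(2n),V(2n+1))$ are i.i.d.\ with compact support in $(0,\infty)^2\times\RM^2$, and let $T_n^E\in{\rm SL}(2,\RM)$ be the transfer matrices over these dimers.

\begin{theo}
\label{theo-1d}
Suppose that the support of the law of $T^{E_0}_n$ generates an unbounded group leaving no finite set of lines invariant, and that $\Nn(E_0-\delta)<\Nn(E_0)<\Nn(E_0+\delta)$ for all $\delta>0$. Let $E_j$ be the eigenvalues of the restriction of $H$ to $\{0,\ldots,2L-1\}$. Then $\sum_j\delta_{2L(\Nn(E_j)-\Nn(E_0))}$ converges in distribution to the Poisson process of intensity one.
\end{theo}

Poisson statistics were first proved by Molchanov \cite{Mo} for a one-dimensional model, and by Minami \cite{Mi} on $\ZM^d$ for potentials with a bounded density. Unfolded statistics and level spacings were treated by Germinet and Klopp \cite{GKl} and Klopp \cite{Kl}. The averaged formulation in (iii) goes back to Minami \cite{Mi2}. For absolutely continuous laws, simplicity is due to Simon \cite{Si}, and Klein and Molchanov \cite{KM} derived it from Minami's estimate. That estimate extends to general laws \cite{CGK}, but gives nothing when $\pp$ has an atom. Dietlein and Elgart \cite{DE} replaced it by a level spacing estimate for continuum models with regular couplings.

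\vspace{.2cm}

For discrete laws, the closest works are those of Bourgain and Imbrie. Bourgain \cite{Bo} obtained Poisson statistics for the one-dimensional Bernoulli model at certain small algebraic couplings, for which the density of states is regular. Imbrie \cite{Im} proved localization, a modulus of continuity of the IDS and bounds on the minimal level spacing in every dimension, at large disorder and for a potential uniformly distributed on a large number of values. The idea of dislodging an eigenvalue shell by shell is taken from that paper. There the large disorder singles out an influential site in advance, which is not possible here. The localization proofs for Bernoulli potentials \cite{BK,DiS,LZ} find influential sites by quantitative unique continuation and then use Sperner's lemma. The argument below uses neither, once (L1) and (L2) are granted. To the best of our knowledge, (i), (iii) and (iv) are new for Bernoulli potentials in dimensions two and three, and so is (ii), which should be compared with the general bound $C/|\log\delta|$ of Craig and Simon \cite{CS}. Theorem~\ref{theo-1d} carries the renewal picture of \cite{DS,DSS} from the critical energy to general energies. Relative Pr\"ufer phases were used to prove Poisson statistics by Killip and Stoiciu \cite{KS}.

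\vspace{.2cm}

Section~\ref{sec-ex} lists models to which the theorems apply. Section~\ref{sec-loc} extracts from (L1) and (L2) the properties of individual eigenvalues that are needed later. Section~\ref{sec-core} contains the second moment argument and proves parts (i) and (ii) of Theorem~\ref{theo-main}. Parts (iii) and (iv) follow in Section~\ref{sec-Poisson}, and Section~\ref{sec-1d} proves Theorem~\ref{theo-1d}.

\section{Examples and scope of the results}
\label{sec-ex}

\noindent{\bf Example} Let $V(x)$ take two values with equal probability. Ding and Smart \cite{DiS} for $d=2$, and Li and Zhang \cite{LZ} for $d=3$, proved (L1) on an interval $I$ at the bottom of the spectrum. They also proved that there are $\varepsilon,p>0$ such that, for $E\in I$ and cubes $Q$ of large dyadic size $\ell$, the bound
$$
|(H_Q-E)^{-1}(x,y)|\;\leq\;\exp\big(\ell^{1-\varepsilon}-\varepsilon|x-y|\big)\;,\qquad x,y\in Q\;,
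$$
holds with probability at least $1-\ell^{-p}$. This implies (L2). Hence Theorem~\ref{theo-main} holds unconditionally for these models. \hfill$\diamond$

\vspace{.2cm}

\noindent{\bf Example} For $d=1$ and any $\pp$, (L1) and (L2) hold on every compact interval, and the group condition of Theorem~\ref{theo-1d} holds at every energy \cite{CKM,BL}. For Bernoulli potentials at large coupling the measure $\Nn$ is not absolutely continuous \cite{CKM}, so unfolding cannot in general be replaced by a linear rescaling. In any dimension, (L1) and (L2) hold at large disorder if $\pp$ is H\"older continuous, with any exponent \cite{CKM,AW}. \hfill$\diamond$

\vspace{.2cm}

\noindent{\bf Example} In \eqref{eq-hop}, let the $t(n)$ be independent and let $t(2n)$ be non-constant, as in the numerical examples of \cite{DS}. Writing $t_0=t(2n)$ and $t_1=t(2n+1)$, one has
$$
T^E_n\;=\;\frac{1}{t_1}\begin{pmatrix}E^2-t_1^2&E\\-E&-1\end{pmatrix}\begin{pmatrix}t_0^{-1}&0\\0&t_0\end{pmatrix}\;.
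$$
Two values of $t_0$ produce a diagonal hyperbolic element of the group. The group is thus unbounded, and a finite invariant set of lines can only contain coordinate axes. For $E\neq0$, the second axis is not mapped to an axis and the first is not fixed. So the group condition of Theorem~\ref{theo-1d} holds at every $E_0\neq0$. Away from the band center and the band edges, the clusters seen in \cite{DS} therefore reflect the mean density only. \hfill$\diamond$

\vspace{.2cm}

Three limitations should be noted. Localization is an input of Theorem~\ref{theo-main}, and no new case of it is proved here. For $d\geq2$, convergence is obtained in measure with respect to $u$, and not for each $u$. Finally, random hopping terms are only treated for $d=1$, because Section~\ref{sec-core} uses perturbations of rank one.

\section{Eigenvalues in the region of localization}
\label{sec-loc}

All functions are real. Throughout, $K$ is a positive integer, and the constants $C,c>0$ may depend on the model, on $I$ and on $K$.

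\subsection{Approximate eigenvalues}

A unit vector $\psi$ is called {\it $K$-localized at $z$} if $|\psi(x)|\leq Ke^{-|x-z|/K}$ for all $x$. Set $\delta_n=e^{-n/(2K)}$. Let $\Ss_n=\Ss_n(V)$ be the set of those $E\in I$ for which there is a unit vector $\phi$, supported in $\Lambda_n$, with
$$
|\phi(x)|\;\leq\;2Ke^{-|x|/K}\;,\qquad\|(H-E)\phi\|\;\leq\;\delta_n\;.
$$
This is a closed condition on $E$ and the restriction of $V$ to $\Lambda_n$. If $n$ is large in terms of $K$, then truncation shows that $\Ss_n$ contains every eigenvalue in $I$ with an eigenfunction that is $K$-localized at $0$.

\begin{lemma}
\label{lem-quasi}
{\rm (a)} $\Ss_n$ is a union of at most $C$ sets of diameter at most $4\delta_n$. An orthonormal family of vectors that are $K$-localized at one site has at most $C$ elements.

\noindent{\rm (b)} For every closed interval $J$,
$$
\PP\big(\exists\,E\in\Ss_n\,:\,[E-2\delta_n,E+2\delta_n]\subset J\big)\;\leq\;C\,\Nn(J)\;.
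$$
\end{lemma}

\noindent{\bf Proof.} The unit vectors bounded by $2Ke^{-|x|/K}$ form a compact set. Split it into $C$ pieces of diameter at most $1$. Two vectors in the same piece satisfy $\langle\phi,\phi'\rangle\geq\frac12$. As $|E-E'|\,\langle\phi,\phi'\rangle\leq\|(H-E)\phi\|+\|(H-E')\phi'\|$, part (a) follows. On the event in (b), the spectral theorem gives $\|\chi_J(H)\phi\|\geq\frac12$. By the Cauchy-Schwarz inequality, $\sum_xe^{-|x|/K}\|\chi_J(H)\delta_x\|^2\geq c$. The expectation of this sum is $C\Nn(J)$. \hfill$\Box$

\subsection{An a priori inequality}

Fix $\alpha\in(0,1)$ with $d(1-\alpha)<\alpha p$, and then $\gamma\in(\alpha\beta,\alpha)$. Set $\mu=m/10$ and
$$
\|h\|_*\;=\;\sup_x\,e^{|x|^\gamma}|h(x)|\;.
$$

\begin{lemma}
\label{lem-reg}
Almost surely, for every eigenvalue $E\in I$ there is $n_0$ such that, for all $|x|>n_0$ and all $f:\ZM^d\to\RM$,
\begin{equation}
\label{eq-reg}
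|f(x)|\;\leq\;\|(H-E)f\|_*\;+\;e^{-\mu|x|^\alpha}\max_{|y-x|\leq|x|^\alpha}|f(y)|\;.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Fix $K$. Let $R$ be a large power of $2$, and set $n=R/2$ and $\ell=\lfloor R^\alpha/4\rfloor$. Cover the annulus $R\leq|x|<2R$ by at most $CR^{d(1-\alpha)}$ translates $z+\Lambda_{\ell/16}$ that meet it. The corresponding cubes $z+Q$ from (L2) are disjoint from $\Lambda_n$. By Lemma~\ref{lem-quasi}(a), at most $C$ points of the grid $I\cap(\min I+\delta_n\ZM)$ lie within $\delta_n$ of $\Ss_n$, and they are determined by the potential in $\Lambda_n$. By independence, the probability that \eqref{eq-L2} fails for one of the cubes at one of these energies is at most $CR^{d(1-\alpha)-\alpha p}$. This is summable over $R$. Hence almost surely, for every $K$, no failure occurs for large $R$.

Let $E\in I$ be an eigenvalue. By (L1) there is $K$ such that $E\in\Ss_n$ for all large $n$. Choose a grid point $E'$ with $|E-E'|\leq\delta_n$, and let $x$ be a site of the annulus, say $x\in z+\Lambda_{\ell/16}$. The restriction of $f$ to $z+Q$ is obtained by applying $(H_{z+Q}-E')^{-1}$ to $(H-E')f$ plus boundary terms. Therefore
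$$
|f(x)|\;\leq\;|Q|\,e^{\ell^\beta}\max_{z+Q}|(H-E)f|\;+\;|Q|\big(e^{\ell^\beta}\delta_n+2d\,e^{-m\ell}\big)\max_{|y-x|\leq2\ell}|f(y)|\;.
$$
On $z+Q$ one has $|(H-E)f|\leq e^{-n^\gamma}\|(H-E)f\|_*$. Since $\alpha\beta<\gamma$, this gives \eqref{eq-reg} for large $R$. \hfill$\Box$

\subsection{Admissible eigenvalues}

Set $n^+=n+\lceil2n^\alpha\rceil$. For an orthogonal projection $P$, define the amplitude and its tail by
$$
a(x)\;=\;\|P\delta_x\|\;=\;\max\big\{|\psi(x)|:\psi\in\Ran P\,,\;\|\psi\|=1\big\}\;,\qquad\bar a(n)\;=\;\sup_{|x|>n}a(x)\;.
$$

\begin{defini}
\label{def-adm}
Let $V\in\Sigma^{\ZM^d}$ and $E\in I$, and let $P\neq0$ be an orthogonal projection with $HP=EP$. The triple $(V,E,P)$ is called {\rm $K$-admissible} if

\vspace{.1cm}

\noindent{\rm (A1)} $\;a(x)\leq Ke^{-|x|/K}$ for all $x$,

\noindent{\rm (A2)} $\;\bar a(n^+)\leq e^{-\mu n^\alpha}\,\bar a(n)$ for all $n\geq K$,

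\noindent{\rm (A3)} $\;\|(\one-P)f\|_\infty\leq K\|(H-E)f\|_*$ for all finitely supported $f$.
\end{defini}

By truncation, (A3) extends to exponentially decaying $f$. By (A1), $P$ has bounded rank and lies in a norm compact set. All conditions are closed. Hence the $K$-admissible triples form a compact metrizable space, where $V$ carries the product topology.

\begin{lemma}
\label{lem-adm}
Almost surely, every eigenvalue in $I$, together with its eigenprojection, is $K$-admissible for all large $K$.
\end{lemma}

\noindent{\bf Proof.} Take $n_0$ as in Lemma~\ref{lem-reg}, and large. If $n\geq n_0$ and $|x|>n^+$, then $|x|-|x|^\alpha>n$. So every bounded solution of $Hf=Ef$ satisfies
$$
\sup_{|x|>n^+}|f(x)|\;\leq\;e^{-\mu n^\alpha}\sup_{|x|>n}|f(x)|\;.
$$
Iteration gives $|f(x)|\leq C'e^{-\mu|x|/6}\|f\|_\infty$, with $C'$ depending on $n_0$. Thus all bounded solutions are eigenfunctions, and (A1) and (A2) hold for large $K$. Moreover, \eqref{eq-reg} implies for every bounded $f$ that
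$$
\|f\|_\infty\;\leq\;\max\Big\{2\|(H-E)f\|_*\;,\;\max_{\Lambda_{n_0}}|f|\Big\}\;.
$$
If (A3) failed for all $K$, there would be $f_i$ with $Pf_i=0$, $\|f_i\|_\infty=1$ and $\|(H-E)f_i\|_*\to0$. By the last inequality, a pointwise limit point $f$ is a non-zero bounded solution. But (A1) and dominated convergence give $Pf=0$, a contradiction. \hfill$\Box$

\begin{lemma}
\label{lem-tail}
There is $C_1>0$ such that every $K$-admissible triple satisfies, for all $n\geq1$,
$$
\bar a(n)\;\geq\;e^{-C_1n}\;,\qquad\sum_{|x|>n}e^{|x|^\gamma}a(x)\;\leq\;Ce^{Cn^\gamma}\,\bar a(n)\;.
$$
\end{lemma}

\noindent{\bf Proof.} Let $\psi\in\Ran P$ be a unit vector. By (A1) there is a site $x$ with $|x|\leq C$ and $|\psi(x)|\geq c$. The eigenvalue equation at $x+e_1$ expresses $\psi(x)$ through values at sites with a larger first coordinate. At one of them $|\psi|\geq|\psi(x)|/C$. Repeating this at most $n+C$ times gives the first bound. For the second, use $a(x)\leq\bar a(n)$ if $|x|\leq2KC_1n$. For larger $|x|$, (A1) and the first bound give $a(x)\leq Ke^{-|x|/(2K)}\bar a(n)$. \hfill$\Box$

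\section{Bound on the density of states}
\label{sec-core}

Let $\Tt$ be a compact set of $K$-admissible triples in which any two projections are at distance at most $\frac12$. They then have a common rank. Let $\Aa_n$ be the event that $V$ agrees on $\Lambda_n$ with the potential of some triple in $\Tt$. These events are compact and decrease with $n$. Set $\eta=(1-\alpha)/2$.

\begin{proposi}
\label{prop-shell}
There is $n_1$, depending on $K$ but not on $\Tt$, such that the following holds for $n\geq n_1$. If the rank is at least $2$, or if all energies in $\Tt$ lie in an interval of length $e^{-3C_1n}$, then
$$
\PP(\Aa_{n^+})\;\leq\;(1-n^{-\eta})\,\PP(\Aa_n)\;.
$$
\end{proposi}

For the proof, fix the potential in $\Lambda_n$ and let $S=\Lambda_{n^+}\setminus\Lambda_n$. Let $\Aa\subset\Sigma^S$ be the compact set of configurations for which $\Aa_{n^+}$ occurs. Until the end of Section~\ref{sec-second}, $\PP$ denotes the product measure on $\Sigma^S$. It has to be shown that $\PP(\Aa)\leq1-n^{-\eta}$, so one may assume $\PP(\Aa)\geq\frac12$.

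\subsection{Deterministic bounds on the amplitudes}

For each $\omega\in\Aa$ choose a triple $(V_\omega,E_\omega,P_\omega)\in\Tt$ whose potential equals the fixed one on $\Lambda_n$ and $\omega$ on $S$. The choice can be made measurable, because a continuous surjection between compact metric spaces has a Borel section. Write $H_\omega$ and $a_\omega$ for the associated operator and amplitude, and set
$$
\varrho_\omega=\bar a_\omega(n)\;,\qquad\varrho=\sup_{\omega\in\Aa}\varrho_\omega\;,\qquad
g=\exp\big(-n^{(\alpha+\gamma)/2}\big)\;,\qquad\epsilon=e^{-\mu n^\alpha}\;.
$$
The notation $X\preceq Y$ means $X\leq Ce^{Cn^\gamma}Y$. For large $n$, each such factor is less than $g^{-1}$, while $\epsilon$ and $\varrho\leq Ke^{-n/K}$ are less than any fixed power of $g$. By Lemma~\ref{lem-tail} and (A2),
\begin{equation}
\label{eq-tails}
\sum_{|x|>n}e^{|x|^\gamma}a_\omega(x)\;\preceq\;\varrho_\omega\;,\qquad\sum_{|x|>n^+}e^{|x|^\gamma}a_\omega(x)\;\preceq\;\epsilon\,\varrho_\omega\;.
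\end{equation}

For $\omega,\sigma\in\Aa$, $\psi\in\Ran P_\omega$ and $\varphi\in\Ran P_\sigma$ one has the identities
\begin{align}
\label{eq-id1}
(H_\omega-E_\omega)\varphi&\;=\;(E_\sigma-E_\omega)\varphi\,+\,(V_\omega-V_\sigma)\varphi\;,\\
\label{eq-id2}
(E_\omega-E_\sigma)\langle\psi,\varphi\rangle&\;=\;\langle\psi,(V_\omega-V_\sigma)\varphi\rangle\;.
\end{align}
Since $\|P_\omega\varphi\|\geq\frac12\|\varphi\|$, the choice $\psi=P_\omega\varphi$ in \eqref{eq-id2} gives
\begin{equation}
\label{eq-energy}
|E_\omega-E_\sigma|\;\preceq\;\varrho_\omega\varrho_\sigma\;.
\end{equation}
Every unit vector in $\Ran P_\omega$ is of the form $P_\omega\varphi$ with $\varphi\in\Ran P_\sigma$ and $\|\varphi\|\leq2$. Hence (A3) implies, for all $x$,
\begin{equation}
\label{eq-comp}
a_\omega(x)\;\leq\;2a_\sigma(x)\,+\,2K\max\big\{\|(H_\omega-E_\omega)\varphi\|_*:\varphi\in\Ran P_\sigma\,,\;\|\varphi\|=1\big\}\;.
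\end{equation}
By (A1), \eqref{eq-tails}, \eqref{eq-id1} and \eqref{eq-energy}, the maximum is $\preceq\varrho_\sigma$. Therefore $\varrho_\omega\preceq\varrho_\sigma$, and so $\varrho_\sigma\geq g\varrho$ for all $\sigma\in\Aa$. By (A2), the supremum defining $\varrho_\sigma$ is attained in $S$. Consequently the sets
$$
B_j(\omega)\;=\;\{x\in S\,:\,a_\omega(x)\geq g^j\varrho\}\;,\qquad j\geq1\;,
$$
are non-empty, and they increase with $j$.

\vspace{.2cm}

From now on $1\leq j\leq3^q$, where $q=\lceil4(d+1)/\eta\rceil+1$ does not depend on $n$. Fix $c_0>0$ such that $\pp(\{v:|v-w|\geq c_0\})\geq c_0$ for all $w\in\RM$. This is possible because $\Sigma$ contains two points.

\begin{lemma}
\label{lem-exit}
Let $\omega\in\Aa$ and $x\in B_j(\omega)$. If $\sigma\in\Sigma^S$ differs from $\omega$ only at $x$, and $|\sigma(x)-\omega(x)|\geq c_0$, then $\sigma\notin\Aa$.
\end{lemma}

\noindent{\bf Proof.} Suppose $\sigma\in\Aa$ and set $\lambda=\omega(x)-\sigma(x)$. The potentials $V_\omega$ and $V_\sigma$ differ only at $x$ and outside $\Lambda_{n^+}$. By \eqref{eq-tails} and \eqref{eq-id2}, all unit vectors $\psi\in\Ran P_\omega$ and $\varphi\in\Ran P_\sigma$ satisfy
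\begin{equation}
\label{eq-shift}
\big|(E_\omega-E_\sigma)\langle\psi,\varphi\rangle-\lambda\,\psi(x)\varphi(x)\big|\;\preceq\;\epsilon\varrho^2\;.
\end{equation}
We claim that $|E_\omega-E_\sigma|\preceq\epsilon\varrho^2$. If the rank is at least $2$, this follows by choosing $\varphi$ with $\varphi(x)=0$ and $\psi$ parallel to $P_\omega\varphi$. Otherwise it holds by assumption, since $\epsilon\varrho^2\geq e^{-3C_1n}$ by Lemma~\ref{lem-tail}.

Now \eqref{eq-shift} yields $a_\omega(x)a_\sigma(x)\preceq\epsilon\varrho^2$, and hence $a_\sigma(x)\preceq\epsilon g^{-j}\varrho$. By \eqref{eq-id1}, the maximum in \eqref{eq-comp} is then also $\preceq\epsilon g^{-j}\varrho$. Thus $a_\omega(x)\preceq\epsilon g^{-j}\varrho$, which contradicts $x\in B_j(\omega)$ for large $n$. \hfill$\Box$

\vspace{.2cm}

The next lemma concerns the fourth corner mentioned in the introduction. Given $\hat\omega\in\Sigma^S$, call $\sigma\in\Aa$ a {\it quiet neighbor of $\hat\omega$ through $z\in S$} if $\sigma=\hat\omega$ on $S\setminus\{z\}$ and $z\notin B_{3j}(\sigma)$. It is not required that $\hat\omega\in\Aa$.

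\begin{lemma}\label{lem-corner}
Let $\omega_1$ be a quiet neighbor of $\hat\omega$ through $y$, and let $\omega_2$ be a quiet neighbor of $\hat\omega$ with $y\in B_j(\omega_2)$. Then every quiet neighbor $\sigma$ of $\hat\omega$ satisfies
$$
B_j(\sigma)\;\subset\;B_{3j}(\omega_1)\cup B_{3j}(\omega_2)\;.
$$
\end{lemma}

\noindent{\bf Proof.} Set $\lambda=\omega_1(y)-\hat\omega(y)$. Let $\sigma$ be a quiet neighbor through $z$, and let $\varphi\in\Ran P_\sigma$ be a unit vector. By \eqref{eq-id1},
\begin{equation}
\label{eq-rankone}
(H_{\omega_1}-E_{\omega_1})\varphi\;=\;\lambda\,\varphi(y)\,\delta_y\,+\,h\;,
\end{equation}
where
$$
h\;=\;(E_\sigma-E_{\omega_1})\varphi\,+\,(\hat\omega(z)-\sigma(z))\varphi(z)\,\delta_z\,+\,\chi_{\{|x|>n^+\}}(V_{\omega_1}-V_\sigma)\varphi\;.
$$
By \eqref{eq-energy}, the condition on $z$ and \eqref{eq-tails},
$$
\|h\|_*\;\preceq\;\varrho^2+g^{3j}\varrho+\epsilon\varrho\;\preceq\;g^{3j}\varrho\;.
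$$
The same applies to a unit vector $\varphi_2\in\Ran P_{\omega_2}$ with $|\varphi_2(y)|\geq g^j\varrho$. Put $b=\varphi(y)/\varphi_2(y)$ and $f=\varphi-b\varphi_2$. Then $|b|\leq g^{-j}$ and $\|f\|\leq2g^{-j}$. The multiples of $\delta_y$ in \eqref{eq-rankone} cancel for $f$, so (A3) gives $\|(\one-P_{\omega_1})f\|_\infty\preceq g^{2j}\varrho$. If now $x\in S$ lies outside $B_{3j}(\omega_1)\cup B_{3j}(\omega_2)$, then
$$
|\varphi(x)|\;\leq\;|b|\,a_{\omega_2}(x)+\|f\|\,a_{\omega_1}(x)+\|(\one-P_{\omega_1})f\|_\infty\;\preceq\;g^{2j}\varrho\;.
$$
As $\varphi$ was arbitrary, $a_\sigma(x)<g^j\varrho$. \hfill$\Box$

\subsection{The second moment estimate}
\label{sec-second}

\noindent{\bf Proof of Proposition~\ref{prop-shell}.} For each $\omega\in\Aa$,
$$
1\;\leq\;|B_1(\omega)|\;\leq\;|B_3(\omega)|\;\leq\;\ldots\;\leq\;|B_{3^q}(\omega)|\;\leq\;n^{d+1}\;.
$$
By the choice of $q$, there is $j\in\{1,3,\ldots,3^{q-1}\}$ with $|B_{3j}(\omega)|\leq n^{\eta/4}|B_j(\omega)|$. Sort the configurations according to $j$ and the dyadic size of $|B_j(\omega)|$. There are at most $C\log n$ classes. Hence there are $j$ and $s\geq1$ such that, with $s'=2n^{\eta/4}s$, the set
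$$
\Cc\;=\;\big\{\omega\in\Aa\,:\,|B_j(\omega)|\geq s\,,\;|B_{3j}(\omega)|\leq s'\big\}
$$
has probability at least $c/\log n$.

For $\sigma\in\Sigma^S$, let $\sigma^{x,v}$ be obtained by replacing $\sigma(x)$ by $v$. Call $(x,v)$ an {\it entrance} for $\sigma$ if
$$
\sigma^{x,v}\in\Cc\;,\qquad x\in B_j(\sigma^{x,v})\;,\qquad|v-\sigma(x)|\geq c_0\;,
$$
and define
$$
D(\sigma)\;=\;\sum_{x\in S}\pp\big(\{v:(x,v)\mbox{ is an entrance for }\sigma\}\big)\;.
$$
By Lemma~\ref{lem-exit}, $D$ vanishes on $\Aa$. For fixed $x$, the exchange $(\sigma,v)\mapsto(\sigma^{x,v},\sigma(x))$ preserves $\PP\otimes\pp$. Therefore
\begin{equation}
\label{eq-first}
\EE\,D\;\geq\;c_0\,s\,\PP(\Cc)\;.
\end{equation}

Next, $\EE\,D^2$ is the measure of the set of tuples $(\sigma,x,v,y,w)$ for which both $(x,v)$ and $(y,w)$ are entrances for $\sigma$. Here $x$ and $y$ carry the counting measure. Write $\omega_1=\sigma^{x,v}$ and $\omega_2=\sigma^{y,w}$.

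Consider first the tuples with $y\in B_{3j}(\omega_1)$. After the exchange that makes $\omega_1$ the integration variable, $x$ and $y$ both range over a set of at most $s'$ sites. These tuples thus have measure at most $(s')^2$. The same holds for the tuples with $x\in B_{3j}(\omega_2)$.

In all remaining tuples $x\neq y$. Let $\hat\omega$ be obtained from $\sigma$ by making both replacements. Then $\omega_1$ and $\omega_2$ are quiet neighbors of $\hat\omega$, through $y$ and $x$ respectively, and $x\in B_j(\omega_1)$, $y\in B_j(\omega_2)$. Use the two exchanges to make $\hat\omega$ the integration variable. Given $\hat\omega$, fix one tuple that leads to it, if there is any. By Lemma~\ref{lem-corner}, the two sites of every other such tuple lie in the set $B_{3j}(\omega_1)\cup B_{3j}(\omega_2)$ of the fixed one, which has at most $2s'$ elements. So the remaining tuples have measure at most $(2s')^2$.

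Altogether $\EE\,D^2\leq6(s')^2=24\,n^{\eta/2}s^2$. With \eqref{eq-first} and the Cauchy-Schwarz inequality,
$$
1-\PP(\Aa)\;\geq\;\PP(D>0)\;\geq\;\frac{(\EE\,D)^2}{\EE\,D^2}\;\geq\;\frac{c}{n^{\eta/2}(\log n)^2}\;\geq\;n^{-\eta}
$$
for large $n$. \hfill$\Box$

\subsection{Conclusion of the argument: simplicity and continuity}

\noindent{\bf Proof of Theorem~\ref{theo-main}(i) and (ii).} Between $n/2$ and $n$, the map $n\mapsto n^+$ can be iterated at least $cn^{1-\alpha}=cn^{2\eta}$ times. Under the assumption of Proposition~\ref{prop-shell}, one therefore has for large $n$
\begin{equation}
\label{eq-iter}
\PP(\Aa_n)\;\leq\;\exp(-cn^\eta)\;.
\end{equation}
The $K$-admissible triples are covered by finitely many sets $\Tt$. For those of rank at least $2$, let $n\to\infty$ in \eqref{eq-iter}. It follows that almost surely no $K$-admissible triple of rank at least $2$ has the potential $V$. By Lemma~\ref{lem-adm}, this proves (i).

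Let $\Nn_K(J)$ be the expectation of the sum of $\|P\delta_0\|^2$ over those eigenvalues in $J\cap I$ that are $K$-admissible with their eigenprojection $P$. By (L1) and Lemma~\ref{lem-adm}, the measures $\Nn_K$ increase to the restriction of $\Nn$ to $I$. The sum is at most $1$, so $\Nn_K(J)$ is bounded by the probability that such an eigenvalue exists. Let $J$ be a closed interval of small length $2\delta$. Restrict each $\Tt$ to the energies in $J$, and apply \eqref{eq-iter} with $n=\lfloor|\log2\delta|/(3C_1)\rfloor$. This gives
$$
\Nn_K(J)\;\leq\;C\exp\big(-c\,|\log\delta|^\eta\big)\;.
$$
By the differentiation theorem for measures, for $\Nn$-almost every $E\in I$ there is $K$ such that $\Nn_K([E-\delta,E+\delta])/\Nn([E-\delta,E+\delta])$ has a positive limit as $\delta\to0$. Hence (ii) holds with $\kappa=\eta/2$. \hfill$\Box$

\section{The Poisson limit}
\label{sec-Poisson}

The decomposition into independent blocks used in this section goes back to \cite{Mo,Mi}. The only inputs are (L1) and parts (i) and (ii) of Theorem~\ref{theo-main}. Let $f\geq0$ be bounded and supported in $[-A,A]$, and set $f_u(v)=f(|\Lambda_L|(v-u))$.

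\subsection{Typical eigenvalues and close pairs}

For an eigenvalue $E\in I$ with normalized eigenfunction $\psi_E$, let the center $x_E$ be the lexicographically first site at which $|\psi_E|$ is maximal. By translation invariance and (L1), for every Borel set $J\subset I$,
\begin{equation}
\label{eq-intensity}
\EE\,\#\{E\in J:x_E=0\}\;=\;\sum_y\EE\!\!\sum_{E\in J,\,x_E=0}\!\!|\psi_E(y)|^2\;=\;\sum_y\EE\!\!\sum_{E\in J,\,x_E=-y}\!\!|\psi_E(0)|^2\;=\;\Nn(J)\;.
\end{equation}
Let $I_K$ be the closed set of those $E\in I$ for which $\Nn([E-\delta,E+\delta])\leq K\exp(-|\log\delta|^\kappa)$ for all $\delta\in(0,1)$. Call an eigenvalue {\it typical} if $E\in I_K$ and $\psi_E$ is $K$-localized at $x_E$. Let $\varepsilon_K$ be the expected number of eigenvalues in $I$ with center $0$ that are not typical. By (L1) and (ii), $\varepsilon_K\to0$ as $K\to\infty$. By Lemma~\ref{lem-quasi}(a), each site is the center of at most $C$ typical eigenvalues.

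\begin{lemma}
\label{lem-pairs}
Let $\pi_L(y)$ be the expected number of pairs of distinct typical eigenvalues $E,E'$ with centers $0$ and $y$ and with $|\Nn(E)-\Nn(E')|\leq2A/|\Lambda_L|$. Then, for fixed $K$,
$$
\lim_{L\to\infty}\;\sum_{|y|\leq2\sqrt L}\pi_L(y)\;=\;0\;.
$$
\end{lemma}

\noindent{\bf Proof.} The maximal non-degenerate intervals on which $\Nn$ is constant are countable in number and have $\Nn$-measure zero. Almost surely they contain no eigenvalue, so that distinct eigenvalues have distinct unfolded values. By dominated convergence, $\pi_L(y)\to0$ for each fixed $y$.

Now let $|y|$ be large and $n=\lfloor|y|/3\rfloor$. For a pair as in the lemma, $E\in\Ss_n(V)\cap I_K$ and $E'\in\Ss_n(V(\cdot+y))\cap I_K$. These two random sets are independent. Condition on the first. By Lemma~\ref{lem-quasi}(a), it lies within $4\delta_n$ of at most $C$ points $e_i\in I_K$. Set $w_n=K\exp(-|\log4\delta_n|^\kappa)$. Then $[E'-2\delta_n,E'+2\delta_n]$ is contained in one of the intervals
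$$
J_i\;=\;\big\{e\in\RM\,:\,|\Nn(e)-\Nn(e_i)|\leq2A/|\Lambda_L|+2w_n\big\}\;.
$$
Since $\Nn(J_i)\leq4A/|\Lambda_L|+4w_n$, Lemma~\ref{lem-quasi}(b) gives
$$
\pi_L(y)\;\leq\;CA\,L^{-d}+C\exp(-c|y|^\kappa)\;.
$$
The first term sums to $O(L^{-d/2})$, and the second is summable over $\ZM^d$. \hfill$\Box$

\subsection{The associated independent blocks}

Let $\ell=\lfloor\sqrt L\rfloor$. Place $M$ disjoint translates $Q_1,\ldots,Q_M$ of $\Lambda_\ell$ in $\Lambda_L$, with $M|\Lambda_\ell|/|\Lambda_L|\to1$. Let $V^b$ equal $V$ on $Q_b$, and an independent copy of $V$, drawn anew for each $b$, outside $Q_b$. Let $\zeta_b$ be the point process of the values $\Nn(E)$, where $E\in I$ runs through the eigenvalues of the operator on $\ZM^d$ with potential $V^b$ whose centers lie in $Q_b$. The $\zeta_b$ are i.i.d., and by \eqref{eq-intensity} their intensity is $|\Lambda_\ell|$ times the Lebesgue measure on $U$. Set $\zeta=\sum_b\zeta_b$.

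\begin{lemma}
\label{lem-match}
$\displaystyle\int_U\EE\,|\xi_{L,u}(f)-\zeta(f_u)|\,du\to0$ as $L\to\infty$.
\end{lemma}

\noindent{\bf Proof.} Fix $K$ and let $n=\lfloor\sqrt\ell\rfloor$. From each $\zeta_b$ retain the typical eigenvalues with $x_E+\Lambda_n\subset Q_b$. Call all retained eigenvalues $e_1,\ldots,e_r$. Then $r\leq C|\Lambda_L|$, and the expected number of discarded points is at most $(\varepsilon_K+o(1))|\Lambda_L|$. Truncating the eigenfunctions to $x_E+\Lambda_n$ gives unit vectors $\phi_i$ with $\|(H_{\Lambda_L}-e_i)\phi_i\|\leq\delta_n$. Their mutual scalar products vanish for different blocks and are at most $C\delta_n$ in modulus within a block. Hence their Gram matrix is at least $\frac12$ for large $L$.

Let $\delta=2\sqrt r\,\delta_n$. For $F\subset\{1,\ldots,r\}$, let $\Pi$ be the spectral projection of $H_{\Lambda_L}$ on the $\delta$-neighborhood of $\{e_i:i\in F\}$. Then $\|(\one-\Pi)\phi_i\|\leq\delta_n/\delta$ for $i\in F$. So every non-trivial combination $\phi=\sum_{i\in F}z_i\phi_i$ satisfies
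$$
\|(\one-\Pi)\phi\|\;\leq\;\tfrac12\Big(\sum_{i\in F}z_i^2\Big)^{1/2}\;<\;\|\phi\|\;.
$$
Thus $\Pi$ has rank at least $|F|$. By Hall's marriage theorem, the $e_i$ can be matched injectively to eigenvalues of $H_{\Lambda_L}$, counted with multiplicity, at distance at most $\delta$. As $e_i\in I_K$, the unfolded values of matched points differ by at most $K\exp(-cL^{\kappa/4})=o(L^{-d})$.

The averaged empirical measure of the $\Nn(E_j)$ converges to the Lebesgue measure on $[0,1]$. So the expected number of them within distance $A/|\Lambda_L|$ of $U$ is $(|U|+o(1))|\Lambda_L|$. All matched ones are among these, and therefore at most $(\varepsilon_K+o(1))|\Lambda_L|$ of these are unmatched on average. Each discarded or unmatched point contributes at most $\|f\|_1/|\Lambda_L|$ to the integral. Each matched pair contributes $o(1/|\Lambda_L|)$, because translations are continuous in $L^1$. The upper limit of the integral is thus at most $2\varepsilon_K\|f\|_1$. Now let $K\to\infty$. \hfill$\Box$

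\subsection{Conclusion of the argument: statistics and spacings}

\noindent{\bf Proof of Theorem~\ref{theo-main}(iii).} By Lemma~\ref{lem-match}, $\xi_{L,u}(f)$ may be replaced by $\zeta(f_u)$. Let $\nu_u$ be the number of points of $\zeta_1$ within $A/|\Lambda_L|$ of $u$. Then
$$
0\;\leq\;\zeta_1(1-e^{-f_u})-\big(1-e^{-\zeta_1(f_u)}\big)\;\leq\;(\nu_u-1)_+\;.
$$
The right side is at most the number of points in this window which are not typical, or which are typical and have another typical point within $2A/|\Lambda_L|$. Consequently
$$
M\int_U\EE\,(\nu_u-1)_+\,du\;\leq\;2A\Big(\varepsilon_K+\sum_{|y|\leq2\ell}\pi_L(y)\Big)\;.
$$
By Lemma~\ref{lem-pairs}, and since $K$ is arbitrary, the left side tends to $0$. Moreover, $M\,\EE\,\zeta_1(1-e^{-f_u})\to\int(1-e^{-f})$ for every interior point $u$ of $U$. It follows that
$$
\EE\,e^{-\zeta(f_u)}\;=\;\big(1-\EE(1-e^{-\zeta_1(f_u)})\big)^M\;\to\;\Phi(f)
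$$
in measure on $U$. This is the first limit.

For the second, it remains to show that the variance of $Z=\int_Ue^{-\zeta(f_u)}du$ tends to $0$. Let $X$ be the number of points of $\zeta_1$ divided by $|\Lambda_\ell|$. Removing $\zeta_1$ changes $Z$ by at most $\min\{1,2AX/M\}$. The Efron-Stein inequality gives
$$
{\rm Var}(Z)\;\leq\;M\,\EE\big(\min\{1,2AX/M\}^2\big)\;\leq\;2A\,\EE\big(X\min\{1,2AX/M\}\big)\;.
$$
Now $X$ is an average of random variables with one fixed integrable law, so it is uniformly integrable in $L$. As $M\to\infty$, the right side tends to $0$. \hfill$\Box$

\vspace{.2cm}

\noindent{\bf Proof of Theorem~\ref{theo-main}(iv).} Let $h_L(s)$ be the Lebesgue measure of $\{u\in U:\xi_{L,u}([0,s])=0\}$. Applying (iii) to $f=\lambda\chi_{[0,s]}$ and letting $\lambda\to\infty$ shows that $h_L(s)\to|U|e^{-s}$ in probability. Let $s_j=|\Lambda_L|(\Nn(E_{j+1})-\Nn(E_j))$. Let $|\Lambda_L|G_L(s)$ be the number of $j$ with $s_j>s$ for which $\Nn(E_j)$ and $\Nn(E_{j+1})$ lie in $U$. A gap contained in $U$ contributes $(s_j-s)_+/|\Lambda_L|$ to $h_L(s)$. Allowing for the two ends of $U$, one finds for $s<s'$
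$$
h_L(s)-h_L(s')\;=\;\int_s^{s'}G_L(r)\,dr\,+\,O(s'/|\Lambda_L|)\;.
$$
Since $G_L$ is monotone, $G_L(s)\to|U|e^{-s}$ in probability. Up to $o(|\Lambda_L|)$, the numerator in (iv) is $|\Lambda_L|G_L(s)$ and the denominator is $|\Lambda_L||U|$. \hfill$\Box$

\section{The case of one dimension}
\label{sec-1d}

\subsection{Pr\"ufer variables}

Lift the projective action of $T_n^E$ to an increasing homeomorphism $F_n^E$ of $\RM$, as in \cite[Section~3]{DS}. It commutes with translation by $\pi$, is non-decreasing in $E$, and is uniformly Lipschitz in both variables for $E$ near $E_0$. Number the dimers of $\{0,\ldots,2L-1\}$ by $1,\ldots,L$, and set $\theta^E_{k,n}=F^E_n\circ\cdots\circ F^E_{k+1}$. By oscillation theory, the number of eigenvalues in $(E,E']$ is the number of points of $\frac\pi2+\pi\ZM$ in $(\theta^E_{0,L}(0),\theta^{E'}_{0,L}(0)]$, and $\theta^E_{0,n}(\theta)/n\to2\pi\Nn(E)$. The IDS is again continuous.

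\vspace{.2cm}

Under the group condition, the random walk of phases modulo $\pi$ at $E_0$ has a unique stationary law, which has no atoms. Moreover, for some number of steps, a small power of the projective distance is strictly contracted in expectation \cite[Chapters~II and V]{BL}. This last property persists for $E$ near $E_0$. Iterating it gives, uniformly in such $E$ and in $\theta,\theta'$,
\begin{equation}
\label{eq-contr}
\PP\Big({\rm dist}\big(\theta^E_{k,n}(\theta)-\theta^E_{k,n}(\theta'),\pi\ZM\big)>e^{-c(n-k)}\Big)\;\leq\;Ce^{-c(n-k)}\;.
\end{equation}
For $E<E'$ let $D_{k,n}=\theta^{E'}_{k,n}(0)-\theta^E_{k,n}(0)\geq0$, and let $W_{k,n}$ be the integer nearest to $D_{k,n}/\pi$. Below, all limits refer to $E,E'\to E_0$ and are uniform in $k\leq n$.

\begin{lemma}
\label{lem-forget}
If in addition $\theta'-\theta\to0$, then, uniformly in $\theta$,
$$
\EE\,\big|\theta^{E'}_{k,n}(\theta')-\theta^E_{k,n}(\theta)-\pi W_{k,n}\big|\;\to\;0\;.
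$$
\end{lemma}

\noindent{\bf Proof.} By monotonicity, $|\theta^E_{k,n}(\theta)-\theta-\theta^E_{k,n}(0)|\leq\pi$. The variable in the lemma is thus bounded, and convergence in probability suffices. Fix a large $r$. For $n-k\leq r$ the Lipschitz bounds give the claim, so let $n-k>r$.

By \eqref{eq-contr}, outside an event of probability $Ce^{-cr}$, the differences $\theta^E_{k,i}(\theta)-\theta^E_{k,i}(0)$ and $\theta^{E'}_{k,i}(\theta')-\theta^{E'}_{k,i}(0)$ are within $e^{-cr}$ of $\pi\ZM$ for all $i\geq k+r$. By the Lipschitz bounds, the nearest multiples of $\pi$ do not change with $i$, and in the limit they agree at $i=k+r$. Hence $\theta^{E'}_{k,n}(\theta')-\theta^E_{k,n}(\theta)$ is within $2e^{-cr}$ of $D_{k,n}$.

Again by \eqref{eq-contr}, outside an event of probability $Ce^{-cr}$, the phases $\theta^E_{k,n}(0)$ and $\theta^{E'}_{k,n}(0)$ are modulo $\pi$ within $e^{-cr}$ of $\theta^E_{n-r,n}(0)$ and $\theta^{E'}_{n-r,n}(0)$. Both of the latter tend to $\theta^{E_0}_{n-r,n}(0)$. So $D_{k,n}$ is within $2e^{-cr}+o(1)$ of $\pi W_{k,n}$. Finally let $r\to\infty$. \hfill$\Box$

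\subsection{The associated renewal process}

\begin{lemma}
\label{lem-renew}
Suppose that $\lambda=2(n-k)(\Nn(E')-\Nn(E))$ stays bounded. Then
$$
\EE\,W_{k,n}\;=\;\lambda+o(1)\;,\qquad\EE\,(W_{k,n}-1)_+\;\leq\;\lambda^2+o(1)\;.
$$
\end{lemma}

\noindent{\bf Proof.} The pair of phases at $E$ and $E'$, taken modulo $\pi$, is a Feller chain on a torus. A Ces\`aro limit of its laws, started at $(0,0)$, is stationary. By Lemma~\ref{lem-forget}, under this law the two phases have lifts $\theta,\theta'$ with $\EE|\theta'-\theta|\to0$. Use them as initial values at time $k$. By stationarity, the mean increment equals the rotation number, namely $\EE(\theta^E_{k,n}(\theta)-\theta)=2\pi(n-k)\Nn(E)$, and likewise for $E'$. Subtracting and using Lemma~\ref{lem-forget} gives the first claim.

Let $\tau$ be the first time with $D_{k,\tau}\geq\pi$. By monotonicity, $D_{k,\tau}\leq\pi+C(E'-E)$, and $D_{k,i}\geq\pi$ for all $i\geq\tau$. Hence
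$$
\{W_{k,n}\geq2\}\;\subset\;\{\tau\leq n\}\;\subset\;\{W_{k,n}\geq1\}\;.
$$
At time $\tau$ the two phases almost agree modulo $\pi$, so the process starts afresh. Precisely, on $\{\tau\leq n\}$ and conditionally on the past up to $\tau$, Lemma~\ref{lem-forget} shows that $W_{k,n}-1-W_{\tau,n}\to0$ in mean. By the first claim, the conditional mean of $W_{\tau,n}$ is at most $\lambda+o(1)$. As also $\PP(\tau\leq n)\leq\EE\,W_{k,n}$, the second claim follows. \hfill$\Box$

\vspace{.2cm}

\noindent{\bf Proof of Theorem~\ref{theo-1d}.} Denote the point process by $\xi_L$. To an interval $(a,b]$ associate the largest energies $E,E'$ at which $2L(\Nn-\Nn(E_0))$ equals $a$ and $b$. By the hypothesis on $\Nn$, both tend to $E_0$ as $L\to\infty$. The last step in the proof of Lemma~\ref{lem-forget} shows that the law of $\theta^E_{0,L}(0)$ modulo $\pi$ converges to the stationary law at $E_0$, which has no atom at $\frac\pi2$. Therefore $\xi_L((a,b])=W_{0,L}$ with probability tending to $1$.

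Split $\{1,\ldots,L\}$ into a fixed number $M$ of consecutive blocks of nearly equal length. By Lemma~\ref{lem-forget}, $W$ is additive over these blocks, and also over adjacent energy intervals, up to errors that tend to $0$ in mean. Let $B\subset(-A,A]$ be a finite disjoint union of intervals $(a,b]$, and let $Y_i$ be the sum of the corresponding variables $W$ for the $i$th block. The $Y_i$ are independent, and $\xi_L(B)=\sum_iY_i$ with probability tending to $1$. Lemma~\ref{lem-renew}, applied to the intervals of $B$ and to $(-A,A]$, gives
$$
\EE\,Y_i\;=\;\frac{|B|}{M}+o(1)\;,\qquad\EE\,(Y_i-1)_+\;\leq\;\frac{4A^2}{M^2}+o(1)\;.
$$
Letting $L\to\infty$ and then $M\to\infty$ shows that $\xi_L(B)$ converges in distribution to a Poisson variable with mean $|B|$. For a simple limit process, convergence of the counts in all such sets $B$ implies convergence of the processes \cite[Chapter~16]{Ka}. \hfill$\Box$

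\end{document}
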